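\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hbar}{\overline{\mathbb H}{}^n}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\arcosh}{arcosh}

\title[Flexibility of closed hyperbolic manifolds]{Systole, Margulis constant and flexibility of closed hyperbolic $n$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

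\begin{document}

\subjclass[2020]{Primary 57M50; Secondary 22E40, 30F40}

\keywords{Hyperbolic manifolds, systole, inradius, Margulis constant, geometric limits, Schottky groups, arithmetic lattices}

\begin{abstract}
We prove that, in every dimension~$n$, each convex cocompact hyperbolic manifold with free fundamental group is a geometric limit of closed hyperbolic $n$-manifolds.
Moreover, a dense set of these manifolds cover closed manifolds with exactly the same thin part.
For free groups, this extends a theorem of Brooks from dimension three to all dimensions.
The closed manifolds are obtained by cutting and regluing arithmetic manifolds along hypersurfaces which need not be totally geodesic.

We deduce that the Margulis constant of closed hyperbolic $n$-manifolds tends to zero at least polynomially in~$n$, which solves a problem of Belolipetsky.
We also show that the lengths and holonomies of all short geodesics can be prescribed up to an arbitrarily small error, and that the injectivity radius can stay below an absolute constant on arbitrarily large balls.
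\end{abstract}

\maketitle

\section{Introduction}

Several basic invariants of a hyperbolic manifold~$M$ describe its short loops.
The \emph{systole}~$\sys(M)$ is the least length of a closed geodesic.
The \emph{inradius} is the supremum of the injectivity radius.
The \emph{Margulis number}~$\mu(M)$ is the supremum of those~$\varepsilon$ for which, at every point, the loops shorter than~$\varepsilon$ generate a virtually abelian group.
Behind the search for optimal bounds on these invariants lies one question: which configurations of short loops occur in manifolds of finite volume?

\medskip

When $M$ has a cusp, Gendulphe~\cite{gen} proved that its inradius is at least $\arcosh(\sqrt5/2)$, whatever the dimension.
Sabourau~\cite{sab} recently showed that, in dimension three, only the Gieseking manifold attains this value.
For closed manifolds, the classical lower bounds on the inradius come from variants of the Margulis lemma and decay exponentially with the dimension; see~\cite{BK} and the table in~\cite[\S1]{gen}.

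\medskip

Examples are easy to produce in infinite volume, since a free group can be deformed by moving its generators.
In dimension three, Brooks~\cite{brooks} showed that every convex cocompact group has arbitrarily small deformations contained in cocompact lattices, so these examples carry over to closed manifolds.
His proof uses circle packings and quasiconformal deformations, and is specific to that dimension.
For $n\geq4$, even the existence of closed manifolds with one very short geodesic required a new construction, due to Agol~\cite{agol}, Belolipetsky--Thomson~\cite{BT} and Bergeron--Haglund--Wise~\cite{BHW}.

\medskip

Our main result is that, for free groups, closed manifolds are as flexible in every dimension as they are in dimension three.

\begin{theorem} \label{theo:limit}
Let $n\geq2$.
Every convex cocompact hyperbolic $n$-manifold with free fundamental group is a geometric limit of closed hyperbolic $n$-manifolds.
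\end{theorem}

No assumption is made on the limit set.
In particular, the group need not be a classical Schottky group, and no round sphere is required to separate its limit set.

\medskip

Theorem~\ref{theo:limit} follows from an exact statement.
Let $k\neq\Q$ be a totally real number field.
Let $q$ be a quadratic form over~$k$ which has signature~$(n,1)$ at one real place and is definite at the others.
For instance, one may take $k=\Q(\sqrt2)$ and $q=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$.
The isometries defined over~$k$ form a dense subgroup~$G(k)$ of $G=\Isom(\HH^n)$.

\begin{theorem} \label{theo:closing}
Let $F\leqslant G(k)$ be a nontrivial convex cocompact free group.
Let $C$ be a compact subset of $N=\HH^n/F$ and let $L>0$.
Then there exists a torsion-free cocompact lattice~$\Gamma$ with $F\leqslant\Gamma\leqslant G(k)$ such that the following holds.
\begin{enumerate}
\item The covering map $N\to M=\HH^n/\Gamma$ is injective on~$C$.
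\item Every closed geodesic of~$M$ of length at most~$L$ lifts to a closed geodesic of~$N$ of the same length.
\end{enumerate}
If $N$ is orientable, then $M$ can be chosen orientable.
\end{theorem}

Thus, for $C$ large enough, the parts of~$N$ and~$M$ swept out by noncontractible loops of length at most~$L$ are isometric.
It is important for the applications that $\Gamma$ contains $F$ itself, since passing to a subgroup of finite index would destroy the short loops.

\medskip

To prove Theorem~\ref{theo:closing}, we first show that any two disjoint compact subsets of $\HH^n\cup\partial\HH^n$ are separated by a hypersurface which is periodic under a convex cocompact subgroup of an arithmetic lattice; see Theorem~\ref{theo:wall}.
This provides a fundamental domain for~$F$ all of whose sides are periodic.
Subgroup separability then places the sides, as disjoint closed hypersurfaces, in a single arithmetic manifold.
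We cut along them and reglue by the generators of~$F$.

Regluing arithmetic manifolds along \emph{totally geodesic} hypersurfaces goes back to Gromov and Piatetski-Shapiro~\cite{GPS}, and its combination with separability is the method of~\cite{agol,BT,BHW}.
Regluing along other surfaces is familiar in dimension three under the name of mutation~\cite{rub}.
Separating two \emph{points} at infinity by a quasiconvex subgroup is the criterion for cubulation in~\cite{BW}.
The new ingredient here is the supply of periodic hypersurfaces of arbitrary shape.

\medskip

Our first application concerns the Margulis lemma.
Kapovich observed that the Margulis constant of~$\HH^n$ tends to zero with~$n$, using free groups of infinite covolume.
This appears in Belolipetsky's survey~\cite[\S5]{bel}, where the corresponding problem for lattices is raised and left open.
We solve it for closed manifolds.

\begin{theorem} \label{theo:margulis}
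There is an absolute constant~$C_0$ such that, for every $n\geq2$, some closed orientable hyperbolic $n$-manifold~$M$ satisfies
\[
\mu(M)\leq C_0\,n^{-1/8}.
\]
More precisely, two loops of length at most $C_0\,n^{-1/8}$, based at the same point of~$M$, generate a free group of rank two.
\end{theorem}

For groups of infinite covolume, the rate $n^{-1/2}$ is stated in~\cite{bel} with a sketch of proof.
We do not rely on that estimate, and give a complete construction with exponent~$\frac18$.
By Theorem~\ref{theo:closing}, any rate achieved by convex cocompact free groups is also achieved by closed manifolds.
No free pair can do better than~$n^{-1/2}$; see Remark~\ref{rem:kesten}.

\medskip

Our second application concerns the systole.
Douba and Huang~\cite{DH} proved that the systoles of closed hyperbolic $n$-manifolds are dense in~$(0,\infty)$.
We can prescribe an entire initial segment of the length spectrum, together with the holonomies.

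\begin{corollary} \label{coro:sys}
Let $g_1,\dots,g_r$ be loxodromic isometries of~$\HH^n$ of translation length less than~$L$.
There exist isometries~$g_i'$ arbitrarily close to~$g_i$ and a closed hyperbolic $n$-manifold with exactly $r$ primitive unoriented closed geodesics of length at most~$L$, whose holonomies are conjugate in~$G$ to $g_1',\dots,g_r'$.
\end{corollary}

Our last application concerns the inradius.
It shows that no argument confined to a bounded neighborhood of an arbitrary point can produce embedded balls whose radius grows with the dimension.

\begin{corollary} \label{coro:inradius}
There is an absolute constant~$c_0$ such that, for every $n\geq2$ and every $R>0$, some closed hyperbolic $n$-manifold contains a metric ball of radius~$R$ on which the injectivity radius is at most~$c_0$.
\end{corollary}

We do not decide whether the inradius of closed hyperbolic manifolds has a positive lower bound independent of the dimension.
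Theorem~\ref{theo:margulis} shows that such a bound cannot come from a dimension-free Margulis lemma.

\section{Preliminaries}

We use the hyperboloid model of~$\HH^n$ defined by~$q$, and denote by $\langle\cdot,\cdot\rangle$ the associated bilinear form.
After scaling, we may assume that this form has coefficients in the ring of integers~$\OO_k$.
We fix a base point~$o$ and write $\Hbar=\HH^n\cup\partial\HH^n$.
The open ball of radius~$R$ about~$x$ is denoted by~$B(x,R)$.

\subsection{Quasi-geodesics}
The Gromov product is
\[
(x|y)_z=\tfrac12\bigl(d(x,z)+d(y,z)-d(x,y)\bigr).
\]
A subset of~$\HH^n$ is \emph{$c$-quasiconvex} if every segment joining two of its points lies in its $c$-neighborhood.
We need two standard forms of the local-to-global principle; see~\cite[Chapter~3]{CDP} and~\cite[Chapter~5]{GH}.

\begin{lemma} \label{lem:local}
Let $x_0,\dots,x_m$ be points of~$\HH^n$.
\begin{enumerate}
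\item For all $\lambda\geq1$ and $b\geq0$, there exist $\ell,\lambda',b',c'$, depending only on $\lambda$ and~$b$, with the following property.
If
\[
\lambda^{-1}|i-j|-b\leq d(x_i,x_j)\leq\lambda|i-j|
\]
whenever $|i-j|\leq\ell$, then the same inequalities hold for all~$i,j$ with $\lambda',b'$ in place of~$\lambda,b$, and $[x_0,x_m]$ lies in the $c'$-neighborhood of $\{x_0,\dots,x_m\}$.
\item Suppose that $(x_{i-1}|x_{i+1})_{x_i}\leq b$ and $d(x_{i-1},x_i)\geq2b+10$ for all~$i$.
Then $d(x_0,x_m)\geq m$, and $[x_0,x_m]$ lies in a neighborhood of $\bigcup_i[x_{i-1},x_i]$ whose radius depends only on~$b$.
\end{enumerate}
\end{lemma}

\subsection{Convex cocompact groups}
Let $K\leqslant G$ be a discrete group with limit set~$\Lim(K)$, and let $\Omega(K)=\partial\HH^n\setminus\Lim(K)$.
The action of~$K$ on $\HH^n\cup\Omega(K)$ is properly discontinuous.
The group~$K$ is \emph{convex cocompact} if this action is cocompact.
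This holds if and only if the orbit~$K.o$ is quasiconvex, and also if and only if $K$ is finitely generated and its orbit map is a quasi-isometric embedding.

\begin{lemma} \label{lem:stable}
Let $F\leqslant G$ be a convex cocompact free group.
There are homomorphisms $\rho_j:F\to G(k)$ converging to the inclusion, whose orbit maps are quasi-isometric embeddings with uniform constants.
The groups~$\rho_j(F)$ are free and convex cocompact, and converge to~$F$ in the Chabauty topology.
\end{lemma}

\begin{proof}
The group~$G(k)$ is dense in~$G$, because $G$ is generated by reflections and $k^{n+1}$ is dense in~$\R^{n+1}$.
Approximate a basis of~$F$ by elements of~$G(k)$.
The inequalities of Lemma~\ref{lem:local}(1) for words of length at most~$\ell$ involve finitely many elements, so they persist after a small perturbation, with slightly worse constants.
This gives uniform constants for all words.
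Only words of bounded length can then move~$o$ by a bounded amount, and Chabauty convergence follows.
\end{proof}

Geometric convergence of pointed hyperbolic manifolds is equivalent to Chabauty convergence of suitable conjugates of their deck groups.

\subsection{Arithmetic lattices}
Since $k\neq\Q$, the form~$q$ is anisotropic over~$k$ and $G(\OO_k)$ is a cocompact lattice in~$G$.
It is residually finite and is commensurated by~$G(k)$.
Throughout the article, $\Lambda$ denotes a torsion-free, orientation-preserving subgroup of finite index in~$G(\OO_k)$.

The one deep result that we use is the following separability theorem of Bergeron, Haglund and Wise~\cite{BHW}; see also~\cite{HW}.

\begin{theorem} \label{theo:BHW}
Let $\Delta\leqslant\Lambda$ be a convex cocompact subgroup and let $E$ be a finite subset of~$\Lambda\setminus\Delta$.
Then some subgroup of finite index in~$\Lambda$ contains~$\Delta$ and is disjoint from~$E$.
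\end{theorem}

\section{Walls in arithmetic hyperbolic manifolds}

In this section, we construct periodic hypersurfaces with prescribed separation properties.

\begin{definition}
A \emph{wall} for~$\Lambda$ is a pair~$(W,K)$, where $K\leqslant\Lambda$ is convex cocompact and $W\subset\HH^n$ is a closed $K$-invariant domain whose boundary~$\Sigma$ is smooth, nonempty and compact modulo~$K$.
Neither $W$ nor~$\Sigma$ is assumed to be connected.
\end{definition}

The hypersurface~$\Sigma$ and each of its metric neighborhoods accumulate at infinity exactly on~$\Lim(K)$.
Replacing $K$ with a subgroup of finite index gives another wall.

\begin{theorem} \label{theo:wall}
Let $A^+$ and~$A^-$ be disjoint compact subsets of~$\Hbar$, both meeting~$\partial\HH^n$.
There is a wall~$(W,K)$ for~$\Lambda$ such that
\[
A^+\cap\HH^n\subset W,\qquad A^-\cap W=\emptyset,
\]
and the closure of $\Sigma=\partial W$ in~$\Hbar$ is disjoint from~$A^+\cup A^-$.
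\end{theorem}

The proof occupies the rest of this section.
We start from a finite union of half-spaces and show that its boundary agrees, on an arbitrarily large ball, with a periodic and uniformly quasiconvex set.

\subsection{A finite arrangement}
Set $A^\pm_\infty=A^\pm\cap\partial\HH^n$.
Cover~$A^+_\infty$ by finitely many open round disks whose closures avoid~$A^-_\infty$.
These disks bound open half-spaces
\[
P_j=\{x\in\HH^n\mid\langle x,v_j\rangle>0\},\qquad 1\leq j\leq\nu,
\]
with boundary hyperplanes~$\Pi_j$.
After perturbing and rescaling the vectors~$v_j$, we may assume that $v_j\in\OO_k^{n+1}$ and that
\begin{equation} \label{eq:generic}
\det\bigl(\langle v_j,v_l\rangle\bigr)_{j,l\in J}\neq0\qquad\text{whenever }1\leq|J|\leq n+1.
\end{equation}
Let $P=\bigcup_jP_j$.
Its boundary $\partial P\subset\HH^n$ is nonempty, and the closure of~$\partial P$ in~$\Hbar$ avoids $A^+_\infty\cup A^-_\infty$.

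A \emph{facet} of a locally finite arrangement of hyperplanes is the closure of one of its cells of codimension one.
Facets are convex.
Choose $r_0\geq1$ so that $B(o,r_0)$ meets every facet of every subarrangement~$(\Pi_j)_{j\in J}$, and set $c=2r_0+2$.
If $E$ and~$E'$ are two such facets, then thinness of quadrilaterals shows that
\begin{equation} \label{eq:facets}
E\cup E'\text{ is $c$-quasiconvex.}
\end{equation}

\subsection{Congruence subgroups}
Let $R$ be a large parameter, which will be fixed in Lemma~\ref{lem:color}.
The following variation on Millson's argument~\cite{millson} controls the translates of our arrangement at scale~$R$.

\begin{lemma} \label{lem:congruence}
There is a subgroup $\Lambda_R\leqslant\Lambda$ of finite index with the following properties.
\begin{enumerate}
\item For $g\in\Lambda_R$, the hyperplane~$g.\Pi_j$ determines both~$j$ and the vector~$g.v_j$.
\item The hyperplanes~$g.\Pi_j$, with $g\in\Lambda_R$, which meet a given ball of radius~$R$ form an isometric image of a subarrangement~$(\Pi_j)_{j\in J}$.
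\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_R$ consist of the elements of~$\Lambda$ congruent to the identity modulo a large integer~$p$.
Suppose that $g.\Pi_j$ and~$g'.\Pi_l$ meet the same ball of radius~$R$, and consider
\[
\alpha=\langle g.v_j,g'.v_l\rangle-\langle v_j,v_l\rangle\in p\,\OO_k.
\]
The two hyperplanes are at distance at most~$2R$, so
\[
|\langle g.v_j,g'.v_l\rangle|\leq\cosh(2R)\sqrt{q(v_j)q(v_l)}.
\]
At every other place, the form is definite and the Cauchy--Schwarz inequality bounds the corresponding conjugate.
Hence all conjugates of~$\alpha$ are bounded independently of $g$, $g'$ and~$p$.
For $p$ larger than this bound, the algebraic integer~$\alpha/p$ has norm less than one in absolute value, and so $\alpha=0$.

When $j=l$, it follows that $g.v_j-g'.v_j$ is an isotropic vector over~$k$, and therefore zero.
Thus the hyperplanes meeting the ball are indexed by a subset~$J$, and their normal vectors have the same Gram matrix as~$(v_j)_{j\in J}$.
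By~\eqref{eq:generic}, no two of these vectors are proportional, which proves~(1).
Also by~\eqref{eq:generic}, both families span nondegenerate subspaces of dimension $\min\{|J|,n+1\}$.
Witt's extension theorem now gives~(2).
\end{proof}

The hyperplanes~$g.\Pi_j$, with $g\in\Lambda_R$, thus form a locally finite arrangement~$\mathcal A$, which is invariantly cooriented by the vectors~$g.v_j$.
The only hyperplanes of~$\mathcal A$ meeting~$B(o,R)$ are $\Pi_1,\dots,\Pi_\nu$.

\subsection{A quasiconvex level set}
On the complement of~$\mathcal A$, there is a unique locally constant integer-valued function~$h$ which increases by one at each positive crossing of a hyperplane and satisfies
\[
h(x)=\#\{j\mid x\in P_j\}\qquad\text{for }x\in B(o,R).
\]
Indeed, $h(x)-h(y)$ is the signed count of the finitely many hyperplanes separating $x$ from~$y$.
By invariance of the coorientation,
\[
h(g.x)=h(x)+\chi(g)
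\]
for a homomorphism $\chi:\Lambda_R\to\Z$.

Let $Y$ be the boundary of the closure of~$\{h\geq1\}$.
It is the union of those facets of~$\mathcal A$ which have $h=0$ on one side and $h=1$ on the other.
It is invariant under~$\ker\chi$, and
\begin{equation} \label{eq:agree}
Y\cap B(o,R)=\partial P\cap B(o,R).
\end{equation}

A \emph{chain} is a finite sequence of points of~$Y$ in which consecutive points are at distance at most~$3c$.
Two points of~$Y$ are \emph{equivalent} if a chain joins them.
Every facet in~$\partial P$ is convex and meets~$B(o,r_0)$, so the set~\eqref{eq:agree} lies in a single equivalence class.
Denote this class by~$Y_0$, and its stabilizer in~$\ker\chi$ by~$K$.

\begin{lemma} \label{lem:quasiconvex}
For $R$ large enough, $Y_0$ is $c'$-quasiconvex, where $c'$ does not depend on~$R$.
Moreover, $K$ is convex cocompact and $\Lim(K)=\overline{Y_0}\cap\partial\HH^n$.
\end{lemma}

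\begin{proof}
Let $y,y'\in Y$ with $d(y,y')\leq R/2$.
Consider the finite arrangement formed by the hyperplanes of~$\mathcal A$ meeting~$B(y,R)$.
It has facets $E\ni y$ and $E'\ni y'$ whose intersections with this ball lie in~$Y$.
By Lemma~\ref{lem:congruence} and~\eqref{eq:facets}, each point of~$[y,y']$ is within distance~$c$ of a point of~$E\cup E'$.
For $R>2c$, the latter point lies in~$B(y,R)$, and hence in~$Y$.
Subdividing~$[y,y']$ into segments of length at most~$c$, we obtain a chain from $y$ to~$y'$ with at most $d(y,y')/c+1$ steps.

Now, join two arbitrary points of~$Y_0$ by a chain $y_0,\dots,y_m$ with $m$ minimal.
By the previous paragraph,
\[
c\,(|i-j|-1)\leq d(y_i,y_j)\leq3c\,|i-j|\qquad\text{whenever }|i-j|\leq\frac{R}{6c}.
\]
Since $c$ does not depend on~$R$, the first assertion follows from Lemma~\ref{lem:local}(1).

Let $Q$ be a compact set with $\Lambda_R.Q=\HH^n$.
If $g.Q$ meets~$Y$, then $h$ takes the value~$-\chi(g)$ within distance one of~$Q$.
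This leaves finitely many possibilities for~$\chi(g)$, so $Y$ is compact modulo~$\ker\chi$.
The group~$\ker\chi$ permutes the equivalence classes, which are closed and of which only finitely many meet a given compact set.
Therefore $Y_0/K$ is compact.
The orbit~$K.o$ is then at finite Hausdorff distance from the quasiconvex set~$Y_0$, which proves the second assertion.
\end{proof}

\begin{lemma} \label{lem:color}
For $R$ large enough, there is a partition $\Omega(K)=\Omega^+\sqcup\Omega^-$ into open sets such that $A^\pm_\infty\subset\Omega^\pm$.
Both sets are invariant under a subgroup of index at most two in~$K$.
\end{lemma}

\begin{proof}
Choose open neighborhoods~$V^\pm$ of~$A^\pm_\infty$ in~$\Hbar$, independent of~$R$, whose closures avoid~$\overline{\partial P}$, with $V^+\cap\HH^n\subset P$ and $V^-\cap P=\emptyset$.
We may take each of them to be the part of a cone with vertex~$o$ which lies outside a fixed ball about~$o$.

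We first show that $Y_0$ avoids~$V^\pm$ for $R$ large.
Inside~$B(o,R)$, this follows from~\eqref{eq:agree}.
Let $y\in Y_0\setminus B(o,R)$ and fix $y_0\in\partial P\cap B(o,r_0)$.
The segment~$[y_0,y]$ contains a point~$z$ at distance~$R/2$ from~$o$.
By Lemma~\ref{lem:quasiconvex} and~\eqref{eq:agree}, this point is within distance~$c'$ of~$\partial P$.
In the Euclidean metric of the ball model centered at~$o$, the distances from $y$ to~$z$ and from $z$ to~$\partial P$ therefore tend to zero as $R\to\infty$, uniformly in~$y$.
Hence $y\notin V^\pm$ for $R$ large.
We now fix such an~$R$.

Next, we color the two sides of~$Y_0$.
A ball of radius~$c$ meets at most one equivalence class.
On such a ball, consider the indicator function of the closure of~$\{h\geq1\}$ if the ball meets~$Y_0$, and the zero function otherwise.
On the intersection of two balls, these functions differ by a constant.
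As $\HH^n$ is simply connected, after adding constants they patch together to a locally constant function
\[
\kappa:\HH^n\setminus Y_0\to\Z/2\Z.
\]
This function is unique up to an additive constant, so a subgroup of index at most two in~$K$ preserves it.
We normalize it to agree with the indicator function of~$P$ on~$B(o,R)$.
Every point of~$V^\pm\cap\HH^n$ can be moved radially into~$B(o,R)$ without leaving~$V^\pm$.
Thus $\kappa=1$ on~$V^+\cap\HH^n$ and $\kappa=0$ on~$V^-\cap\HH^n$.
Finally, $\kappa$ extends continuously to $\partial\HH^n\setminus\overline{Y_0}=\Omega(K)$, and its two level sets give the partition.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:wall}]
Replace~$K$ with the subgroup given by Lemma~\ref{lem:color}.
The sets~$A^\pm$ are compact in~$\HH^n\cup\Omega(K)$.
So only finitely many $g\in K$ satisfy $g.A^+\cap A^-\neq\emptyset$, and the identity is not one of them.
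By residual finiteness, we may pass to a subgroup of finite index containing none of them.
Then
\[
K.A^+\cup\Omega^+\qquad\text{and}\qquad K.A^-\cup\Omega^-
\]
project to disjoint closed subsets of the compact manifold $(\HH^n\cup\Omega(K))/K$, which together contain its boundary.
Take a smooth function~$\psi$ on this manifold, equal to~$1$ near the first subset and to~$0$ near the second, and a regular value $t\in(0,1)$.
The level set~$\{\psi=t\}$ is a nonempty compact hypersurface in the interior.
The preimage~$W$ of~$\{\psi\geq t\}$ in~$\HH^n$ has the required properties, since its boundary accumulates at infinity only on~$\Lim(K)$.
\end{proof}

\section{Closed manifolds with a prescribed thin part}

In this section, we prove Theorems~\ref{theo:closing} and~\ref{theo:limit}.
Let $F$, $N$, $C$ and~$L$ be as in Theorem~\ref{theo:closing}.
Only finitely many conjugacy classes of~$\Lambda$ have translation length at most~$L$.
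By residual finiteness, we may therefore assume that
\begin{equation} \label{eq:sysLambda}
\sys(\HH^n/\Lambda)>L.
\end{equation}
Fix a basis $f_1,\dots,f_r$ of~$F$ and let $S=\{f_1^{\pm1},\dots,f_r^{\pm1}\}$.

\subsection{A fundamental domain bounded by walls}

\begin{lemma} \label{lem:domain}
There are walls $(W_s,K_s)$ for~$\Lambda$, indexed by $s\in S$, with boundaries~$\Sigma_s$, such that the following holds.
\begin{enumerate}
\item The domains~$W_s$ are pairwise disjoint, and so are the closures of the hypersurfaces~$\Sigma_s$ in~$\Hbar$.
\item The isometry~$s$ maps $W_{s^{-1}}$ onto the closure of~$\HH^n\setminus W_s$, and $sK_{s^{-1}}s^{-1}=K_s$.
\item The closure~$D$ of $\HH^n\setminus\bigcup_sW_s$ is a locally finite fundamental domain for~$F$.
The manifold~$N$ is obtained from~$D$ by gluing $\Sigma_{s^{-1}}$ to~$\Sigma_s$ by~$s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the Cayley tree of~$F$, with edges of length one, and let $\overline T=T\cup\partial T$.
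The group~$F$ acts freely, properly and cocompactly on the manifold~$\HH^n\cup\Omega(F)$.
Since $T$ is contractible, there is a continuous equivariant map $\varphi:\HH^n\cup\Omega(F)\to T$.
Extend it to~$\Hbar$ by the equivariant homeomorphism $\Lim(F)\to\partial T$.
This extension is continuous, because the translates of a compact subset of~$\HH^n\cup\Omega(F)$ have Euclidean diameters tending to zero in the ball model.

For $s\in S$, removing the open middle third~$I_s$ of the edge~$[1,s]$ splits~$\overline T$ into two compact sets.
Let $A_s^+$ be the preimage under~$\varphi$ of the one containing~$s$, and $A_s^-$ the preimage of the one containing~$1$.
These are disjoint compact sets meeting~$\partial\HH^n$, and $s.A^\pm_{s^{-1}}=A^\mp_s$.

For $s=f_i$, let $(W_s,K_s)$ be the wall given by Theorem~\ref{theo:wall} for~$A_s^\pm$.
Since $s$ commensurates~$\Lambda$, we may replace~$K_s$ with its finite-index subgroup $K_s\cap s\Lambda s^{-1}$.
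Then (2) defines a wall $(W_{s^{-1}},K_{s^{-1}})$ for~$\Lambda$, which satisfies the conclusion of Theorem~\ref{theo:wall} for~$A^\pm_{s^{-1}}$.

The sets $\Hbar\setminus A_s^-$ are pairwise disjoint, and each contains the corresponding $W_s$ and~$\overline{\Sigma_s}$.
This proves~(1).
For~(3), note that $D$ contains all points of~$\HH^n$ mapped within distance~$\frac13$ of the vertex~$1$, and is itself mapped within distance~$\frac23$ of it.
Over~$I_s$, the only translates of~$D$ which occur are $D$ and~$s.D$.
By~(2), they occupy exactly the two sides of~$\Sigma_s$.
\end{proof}

We refer to~$W_s$ as the \emph{outer side} of~$\Sigma_s$, and to its complement as the \emph{inner side}.
Thus $s$ maps the inner side of~$\Sigma_{s^{-1}}$ to the outer side of~$\Sigma_s$, and vice versa.

Let $Z_s$ be the closed $L$-neighborhood of~$\Sigma_s$.
It is compact modulo~$K_s$.
Since the limit sets of the groups~$K_s$ are pairwise disjoint, the set
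\begin{equation} \label{eq:E}
E=\bigcup_{s\neq t}\,Z_s\cap\Sigma_t\subset D
\end{equation}
is compact.
Enlarging~$C$, we may assume that it is a closed metric neighborhood of the convex core of~$N$ and that it contains the $L$-neighborhood of the image of~$E$.
Let $\widehat C$ be the preimage of~$C$ in~$D$.
It is compact, so it lies in the interior of a closed ball $B\subset\HH^n$.

\subsection{Embedding the walls}
The next lemma is a ping-pong argument, in the spirit of~\cite{gitik} and~\cite{BC}, followed by Scott's use of separability~\cite{scott}.

\begin{lemma} \label{lem:embed}
After replacing the groups~$K_s$ with subgroups of finite index which still satisfy $sK_{s^{-1}}s^{-1}=K_s$, there is a subgroup $\Lambda'\leqslant\Lambda$ of finite index containing them all such that, for $g\in\Lambda'$ and $s,t\in S$,
\begin{align}
g.B\cap B\neq\emptyset&\ \Longrightarrow\ g=1, \label{eq:BB}\\
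g.B\cap Z_s\neq\emptyset&\ \Longrightarrow\ g\in K_s, \label{eq:BZ}\\
g.Z_t\cap Z_s\neq\emptyset&\ \Longrightarrow\ g\in K_sK_t. \label{eq:ZZ}
\end{align}
\end{lemma}

\begin{proof}
Choose pairwise disjoint open neighborhoods~$U_s$ of~$\Lim(K_s)$ in~$\Hbar$, such that $U_s$ avoids~$B$ and every~$Z_t$ with $t\neq s$.
Disjointness of the limit sets also gives a constant~$b$ such that
\[
(g.o\,|\,g'.o)_o\leq b\qquad\text{for }g\in K_s,\ g'\in K_t,\ s\neq t.
\]
By proper discontinuity, all but finitely many $g\in K_s$ satisfy
\begin{equation} \label{eq:pingpong}
g.(\Hbar\setminus U_s)\subset U_s\qquad\text{and}\qquad d(o,g.o)\geq2b+10.
\end{equation}
By residual finiteness, we can pass to subgroups of finite index in which every nontrivial element satisfies~\eqref{eq:pingpong}.
We do so simultaneously for~$K_s$ and its conjugate~$K_{s^{-1}}$.

Let $\Delta$ be the group generated by the groups~$K_s$.
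Write a nontrivial element of~$\Delta$ as $g=g_1\cdots g_m$, where $g_i\in K_{s_i}\setminus\{1\}$ and $s_i\neq s_{i+1}$.
Lemma~\ref{lem:local}(2) applies to the points $g_1\cdots g_i.o$.
Each segment between two consecutive points is uniformly close to~$\Delta.o$, since the groups~$K_s$ are convex cocompact.
Hence $\Delta.o$ is quasiconvex and $\Delta$ is convex cocompact.

By~\eqref{eq:pingpong}, the element~$g$ maps the complement of~$U_{s_m}$ into~$U_{s_1}$.
This gives~\eqref{eq:BB} for $g\in\Delta$.
To check~\eqref{eq:ZZ}, delete the first factor of~$g$ if it lies in~$K_s$ and the last factor if it lies in~$K_t$.
This does not affect the hypothesis.
If some factors remained, their product would map~$Z_t$ into a set~$U_{s'}$ with $s'\neq s$, which avoids~$Z_s$.
So $g\in K_sK_t$.
The same argument, deleting only the first factor, gives~\eqref{eq:BZ} for $g\in\Delta$.

The set $Z=B\cup\bigcup_sZ_s$ is covered by the $\Delta$-translates of a compact set.
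Hence the elements $g\in\Lambda$ with $g.Z\cap Z\neq\emptyset$ lie in finitely many double cosets of~$\Delta$.
By Theorem~\ref{theo:BHW}, there is a finite-index subgroup $\Lambda'\geqslant\Delta$ avoiding all of these double cosets except~$\Delta$ itself.
The three implications then hold for every $g\in\Lambda'$.
\end{proof}

Consider the closed manifold $X=\HH^n/\Lambda'$.
By~\eqref{eq:ZZ} with $t=s$, the quotient~$Z_s/K_s$ embeds in~$X$.
In particular, $S_s=\Sigma_s/K_s$ is a closed embedded hypersurface of~$X$, with well-defined inner and outer sides.
These hypersurfaces are pairwise disjoint.
Indeed, if $g.\Sigma_t$ meets~$\Sigma_s$, then $g\in K_sK_t$, so $\Sigma_t$ meets~$\Sigma_s$ and $t=s$.
By Lemma~\ref{lem:domain}(2), each generator~$s$ induces an isometry
\begin{equation} \label{eq:collar}
Z_{s^{-1}}/K_{s^{-1}}\longrightarrow Z_s/K_s
\end{equation}
which takes $S_{s^{-1}}$ to~$S_s$ and exchanges inner and outer sides.

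\subsection{Cutting and regluing}
Cut~$X$ along all the hypersurfaces~$S_s$.
Each of them gives an inner and an outer copy in the boundary of the cut manifold.
For every $s=f_i$, use~\eqref{eq:collar} to glue the inner copy of~$S_{s^{-1}}$ to the inner copy of~$S_s$, and the outer copy to the outer copy.
We call the images of these copies the \emph{seams}.

Since \eqref{eq:collar} exchanges the sides, each seam has a neighborhood isometric to a neighborhood of~$S_s$ in~$X$.
The result is therefore a closed hyperbolic manifold~$M'$, possibly disconnected.
It has an atlas whose transition maps lie in the group generated by $\Lambda'$ and~$F$, which is contained in~$G(k)$.
If $F$ preserves the orientation, then $M'$ is orientable.

\begin{lemma} \label{lem:core}
The inclusion $\widehat C\subset\HH^n$ induces an injective local isometry $C\to M'$.
\end{lemma}

\begin{proof}
By~\eqref{eq:BB}, the ball~$B$ embeds in~$X$.
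By~\eqref{eq:BZ}, the preimage of~$S_s$ in~$B$ is exactly~$\Sigma_s\cap B$.
Hence $D\cap B$ embeds in the cut manifold, with $\Sigma_s\cap B$ going to the inner copy of~$S_s$.
Two points $x\in\widehat C\cap\Sigma_{s^{-1}}$ and $y\in\widehat C\cap\Sigma_s$ are identified in~$M'$ if and only if $y\in K_ss.x$.
Now $s.x$ also belongs to~$\widehat C\subset B$, so by~\eqref{eq:BB} this happens if and only if $y=s.x$.
By Lemma~\ref{lem:domain}(3), these are precisely the identifications which produce~$C$ from~$\widehat C$.
\end{proof}

Let $M$ be the component of~$M'$ containing the image of~$C$.
The universal cover of~$C$ is an $F$-invariant convex subset of~$\HH^n$.
Normalize the developing map of~$M$ to be the inclusion on this subset.
Then $M=\HH^n/\Gamma$, where $\Gamma$ is a torsion-free cocompact lattice with
\[
F\leqslant\Gamma\leqslant G(k),
\]
and the covering map $N\to M$ restricts on~$C$ to the embedding of Lemma~\ref{lem:core}.

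\begin{lemma} \label{lem:short}
Every closed geodesic~$\gamma$ of~$M$ of length at most~$L$ lies in the image of~$C$.
\end{lemma}

\begin{proof}
By~\eqref{eq:sysLambda}, the geodesic~$\gamma$ meets the seams.
They cut it into arcs, which we regard as arcs in~$X$ with endpoints on the hypersurfaces~$S_s$.

Suppose first that each arc has both endpoints on the same hypersurface.
Then only one pair $\{S_s,S_{s^{-1}}\}$ is involved, and every arc lies in the $L$-neighborhood of its hypersurface.
Transport the arcs based on~$S_{s^{-1}}$ by the isometry~\eqref{eq:collar}.
Together with the remaining part of~$\gamma$, they form a closed geodesic of the same length in $Z_s/K_s\subset X$.
This contradicts~\eqref{eq:sysLambda}.

Therefore, some arc runs from $S_s$ to~$S_t$ with $s\neq t$.
It lifts to an arc in~$Z_s$ from~$\Sigma_s$ to a translate~$g.\Sigma_t$, where $g\in K_sK_t$ by~\eqref{eq:ZZ}.
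After translating by an element of~$K_s$, the lift ends at a point $x\in Z_s\cap\Sigma_t$, which belongs to the set~$E$ of~\eqref{eq:E}.
The lift starts on $\Sigma_s\subset\HH^n\setminus W_t$ and does not cross~$\Sigma_t$, so it reaches~$x$ from the inner side.
Thus $\gamma$ passes through the image in~$M$ of the point $\bar x\in C$ represented by~$x$.
Lift~$\gamma$ to a path in~$N$ starting at~$\bar x$.
This path stays in the $L$-neighborhood of~$\bar x$, which is contained in~$C$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:closing}]
The lattice~$\Gamma$ constructed above satisfies~(1) by Lemma~\ref{lem:core}.
Since $C$ embeds in~$M$, it satisfies~(2) by Lemma~\ref{lem:short}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:limit}]
Let $F\leqslant G$ be a convex cocompact free group.
If $F$ is trivial, the result follows from the residual finiteness of~$\Lambda$.
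Otherwise, let $F_j=\rho_j(F)\leqslant G(k)$ be as in Lemma~\ref{lem:stable}.
Apply Theorem~\ref{theo:closing} to~$F_j$, taking for~$C$ the closed ball of radius~$j$ about the image of~$o$.
We obtain torsion-free cocompact lattices $\Gamma_j\geqslant F_j$ in which every element moving~$o$ by at most~$j$ belongs to~$F_j$.
Hence $\Gamma_j$ and~$F_j$ have the same Chabauty limit, namely~$F$.
\end{proof}

\section{Margulis constant of closed hyperbolic \texorpdfstring{$n$}{n}-manifolds}

In this section, we construct convex cocompact free groups with short generators and deduce Theorem~\ref{theo:margulis}.
The guiding idea is that a path made of many short, mutually orthogonal steps escapes at a definite speed.
It underlies both Kapovich's construction~\cite[\S5]{bel} and the embeddings of trees in infinite-dimensional hyperbolic space~\cite{BIM}.
We need approximate orthogonality along exponentially many paths, in a dimension which is only polynomial in their length.

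\subsection{Almost orthogonal edges}
Let $F_2$ be the free group on $a,b$.
For $w\in F_2$ and $s\in\{a,b\}$, denote by~$(w,s)$ the edge of the Cayley tree from $w$ to~$ws$.

\begin{lemma} \label{lem:edges}
There is a constant~$C_1$ with the following property.
For every large integer~$m$ and every $n\geq C_1m^4$, there exist a representation $\pi:F_2\to{\rm SO}(n)$ and unit vectors $u_a,u_b\in\R^n$ such that the vectors $u(w,s)=\pi(w)u_s$ satisfy
\begin{equation} \label{eq:edges}
|u(e)\cdot u(e')|\leq\frac1{1000\,m}
\end{equation}
for any two distinct edges $e,e'$ on a path of length at most~$2m$.
\end{lemma}

\begin{proof}
Identify~$F_2$ with the free subgroup of~${\rm SL}(2,\Z)$ generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
Let $\xi=(1,z)\in\Z^2$, where $z=10^{m+1}$.
A nontrivial element $w=(w_{ij})$ of length at most~$2m$ is not scalar and has entries bounded by~$9^m$.
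Hence
\[
\det(\xi,w\xi)=w_{21}+(w_{22}-w_{11})z-w_{12}z^2
\]
is a nonzero integer of absolute value at most~$10^{3m+3}$.
It has at most $8m/\log m$ prime divisors $p\geq m$.

Let $\mathcal P$ be the set of primes between $m$ and~$24000\,m^2$.
By the prime number theorem, $|\mathcal P|\geq8000\,m^2/\log m$ for $m$ large.
So $w$ fixes the point $[\xi]_p\in\mathbb P^1(\mathbb F_p)$ for a proportion at most $1/(1000\,m)$ of the primes in~$\mathcal P$.

Let $\pi$ be the permutation representation on the disjoint union of the sets $\mathbb P^1(\mathbb F_p)\times\{a,b\}$, for $p\in\mathcal P$, where $F_2$ acts on the first factor.
Its dimension is~$O(m^4)$.
Let $u_s$ be the normalized indicator function of $\{([\xi]_p,s)\mid p\in\mathcal P\}$.
The product $u(w,s)\cdot u(w',s')$ vanishes if $s\neq s'$.
Otherwise, it equals the proportion of primes for which $w^{-1}w'$ fixes~$[\xi]_p$.
This gives~\eqref{eq:edges}.
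Finally, add the summand~$\det\pi$ and trivial summands to obtain a representation in~${\rm SO}(n)$.
\end{proof}

\subsection{Free groups with short generators}

\begin{proposition} \label{prop:short}
For $m$ large and $n\geq C_1m^4$, there are two orientation-preserving isometries of~$\HH^n$ which move~$o$ by $\varepsilon=20/\sqrt m$ and freely generate a convex cocompact group.
\end{proposition}

\begin{proof}
Choose real coordinates in which $\HH^n=\{(t,y)\in\R\times\R^n\mid t^2-|y|^2=1,\ t>0\}$ and $o=(1,0)$.
For a unit vector~$u$, let $\tau(u)$ be the pure translation of length~$\varepsilon$ along the geodesic through~$o$ with direction~$u$.
Define a representation~$\rho$ of~$F_2$ by $\rho(s)=\tau(u_s)\pi(s)$ for $s\in\{a,b\}$.

Let $w$ be a reduced word of length $\ell\leq2m$.
Moving all the rotations to the right gives
\[
\rho(w).o=\tau(v_\ell)\cdots\tau(v_1).o,
\]
where $v_\ell,\dots,v_1$ are, up to sign, the vectors~$u(e)$ of the successive edges from $1$ to~$w$.
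Set $(t_j,y_j)=\tau(v_j)\cdots\tau(v_1).o$.
Then
\begin{equation} \label{eq:step}
t_j=t_{j-1}\cosh\varepsilon+(y_{j-1}\cdot v_j)\sinh\varepsilon,\qquad y_j=y_{j-1}+\beta_jv_j,
\end{equation}
where $\beta_j=t_{j-1}\sinh\varepsilon+(y_{j-1}\cdot v_j)(\cosh\varepsilon-1)$.
Since $|y_{j-1}|\leq t_{j-1}$, we have $|\beta_j|\leq2\varepsilon t_{j-1}$.

Assume by induction that $t_0\leq\dots\leq t_{j-1}$.
By~\eqref{eq:edges},
\[
|y_{j-1}\cdot v_j|\leq\sum_{i<j}|\beta_i|\,|v_i\cdot v_j|\leq\frac{\varepsilon\,t_{j-1}}{250}.
\]
For $\varepsilon$ small, it follows from~\eqref{eq:step} that
\[
0.49\,\varepsilon^2\leq\log(t_j/t_{j-1})\leq0.51\,\varepsilon^2,
\]
and the induction continues.

Now $t_\ell=\cosh d(o,\rho(w).o)$ and $m\varepsilon^2=400$.
Therefore,
\[
196\leq d(o,\rho(w).o)\leq205\ \text{ if }\ell=m,\qquad d(o,\rho(w).o)\geq392\ \text{ if }\ell=2m.
\]
Given an arbitrary reduced word~$w$, consider the images of~$o$ under its prefixes of length $0,m,2m,\dots$
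Consecutive points are at distance at least~$196$, and the Gromov products at the intermediate points are at most~$9$.
Lemma~\ref{lem:local}(2) yields
\[
d(o,\rho(w).o)\geq\lfloor|w|/m\rfloor-m\varepsilon.
\]
Thus the orbit map is a quasi-isometric embedding, and $\rho$ is faithful with convex cocompact image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:margulis}]
For $n$ large, apply Proposition~\ref{prop:short} with $m=\lfloor(n/C_1)^{1/4}\rfloor$.
For the finitely many remaining values of~$n$, take any orientation-preserving Schottky group of rank two.
In both cases, the two generators move~$o$ by less than $C_0\,n^{-1/8}$, for a suitable absolute constant~$C_0$.
By Lemma~\ref{lem:stable}, we may assume that they lie in~$G(k)$.
Theorem~\ref{theo:closing} then places the free group they generate inside the deck group of a closed orientable hyperbolic $n$-manifold.
\end{proof}

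\begin{remark} \label{rem:kesten}
A standard spectral argument shows that the decay for free pairs cannot be faster than polynomial.
Suppose that two isometries move~$o$ by at most~$\varepsilon$ and freely generate a discrete group.
The representation of this group on~$L^2(\partial\HH^n)$ is tempered.
By Kesten's theorem~\cite{kesten}, we get $\Xi(\varepsilon)\leq\sqrt3/2$, where $\Xi$ is the Harish-Chandra function.
The equation $\Xi''+(n-1)\coth(r)\,\Xi'=-\frac14(n-1)^2\,\Xi$ gives $\Xi(r)\geq1-nr^2/8$.
Hence $\varepsilon\geq n^{-1/2}$.
We have not determined the optimal exponent.
\end{remark}

\section{Short geodesics and injectivity radius}

In this section, we derive the two corollaries by choosing suitable Schottky groups.

\subsection{Prescribing the short geodesics}

\begin{proof}[Proof of Corollary~\ref{coro:sys}]
Choose loxodromic elements $g_i'\in G(k)$ close to~$g_i$, of translation length less than~$L$.
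Fix closed half-spaces $Q_1,\dots,Q_r$ at mutual distance greater than~$L$.
The group~$\langle g_i'\rangle$ has a fundamental slab between two hyperplanes orthogonal to its axis, and the interior of this slab contains a half-space with room to spare.
By density of~$G(k)$, there is therefore a conjugate~$f_i$ of~$g_i'$ in~$G(k)$ whose nontrivial powers all map the complement of~$Q_i$ into~$Q_i$.
The elements~$f_i$ freely generate a classical Schottky group~$F$.

An element of~$F$ which is not conjugate to a power of a generator is conjugate to a reduced word~$w$ starting with a power of~$f_i$ and ending with a power of~$f_j$, where $i\neq j$.
This word maps the complement of~$Q_j$ into~$Q_i$, so its translation length is at least $d(Q_i,Q_j)>L$.
Thus the primitive closed geodesics of length at most~$L$ in~$\HH^n/F$ are exactly those of $f_1,\dots,f_r$.
Apply Theorem~\ref{theo:closing}, taking for~$C$ the convex core.
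\end{proof}

\subsection{Large balls with bounded injectivity radius}

\begin{proof}[Proof of Corollary~\ref{coro:inradius}]
Equip~$\partial\HH^n$ with the angular metric seen from~$o$, and set $r_i=100^{-i}$.
We construct Schottky disks in stages $i=1,\dots,I$, where $I>R$.
At stage~$i$, choose a maximal family of pairwise disjoint closed disks of radius~$10r_i$ which avoid all Schottky disks of the earlier stages.
Call them \emph{reserved} disks.
In each of them, place two Schottky disks of radius~$r_i$, centered at distance~$2r_i$ from its center in opposite directions.
Distinct Schottky disks of the stages $1,\dots,i$ are at distance at least~$2r_i$.

To each pair, associate the isometry $f=\sigma\sigma'$.
Here $\sigma'$ is the reflection which fixes~$o$ and exchanges the two disks, and $\sigma$ is the reflection in the hyperplane bounded by one of them.
These isometries freely generate a classical Schottky group~$F$.
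The two hyperplanes of a pair are the bisectors of $[o,f^{\pm1}.o]$.
So the Dirichlet domain~$D$ of~$F$ at~$o$ avoids all the open half-spaces bounded by Schottky disks.

We claim that a point $\xi\in\partial\HH^n$ outside the interiors of the Schottky disks of the stages before~$i$ lies within~$31r_i$ of the center of a reserved disk of stage~$i$.
Indeed, the earlier Schottky disks are at least $200r_i$ apart, so at most one of them is within~$50r_i$ of~$\xi$.
If there is one, move~$\xi$ directly away from it by~$11r_i$.
The disk of radius~$10r_i$ about the resulting point avoids all earlier Schottky disks.
By maximality, it meets a reserved disk, which proves the claim.

Let $x\in D$ with $t=d(o,x)\leq R$, and choose~$i$ with $r_i<e^{-t}\leq r_{i-1}$.
Let $\xi$ be the endpoint of a ray from~$o$ through~$x$.
If $\xi$ lies at depth~$\alpha$ inside a Schottky disk, then this ray enters the corresponding half-space no later than at time $\log\cot(\alpha/2)$.
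Hence $\alpha\leq2e^{-t}\leq200r_i$.
In all cases, $\xi$ is within~$231r_i$ of the center of a reserved disk of stage~$i$.
Since $\frac1{100}\leq r_ie^t<1$, the mirrors of the two reflections $\sigma,\sigma'$ attached to this disk are at a distance from~$x$ bounded by an absolute constant.
Therefore $d(x,f.x)<2c_0$, for an absolute constant~$c_0$.

It follows that every point of the closed ball $\overline{B(o,R)}$ is moved by less than~$2c_0$ by a nontrivial element of~$F$.
By compactness, finitely many elements suffice, and the property persists under small perturbations.
By Lemma~\ref{lem:stable}, we may thus assume that $F\leqslant G(k)$.
In the closed manifold given by Theorem~\ref{theo:closing}, the injectivity radius is at most~$c_0$ on the ball of radius~$R$ about the image of~$o$.
\end{proof}

\end{document}
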